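\documentclass[a4paper,twoside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{observation}[theorem]{Observation}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\rig}{rig}
\newcommand{\mt}[3]{\mathrel{\langle #1,#2\rangle_{#3}}}
\newcommand{\emp}{\emptyset}

\begin{document}

\title{Finite models of metrically homogeneous graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hubi\v cka, Kompatscher and Kone\v cn\'y listed the cycles which obstruct completions in the primitive 3-constrained classes of finite diameter from Cherlin's catalogue of metrically homogeneous graphs. We use these cycles and the magic semigroup to prove that all these graphs have the finite model property. For every $k$ we construct a finite member of the class, with at most $2^{k^{O(1)}}$ points, which realises every permitted one-point extension of each of its subspaces with at most $k$ points.

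In particular, the integer Urysohn space of any finite diameter is pseudofinite, and for every $n\geq 3$ there is a pseudofinite $\omega$-categorical theory with $\mathrm{SOP}_n$.
\end{abstract}

\maketitle

\section{Introduction}
A structure is \emph{pseudofinite}, or has the \emph{finite model property}, if every first-order sentence true in it is also true in some finite structure. A connected graph is \emph{metrically homogeneous} if every isometry between finite subsets of its path metric extends to an automorphism. Cherlin~\cite{Che22} compiled a catalogue of such graphs. Its core consists of the primitive graphs of finite diameter which are determined by forbidden triangles. The basic example is the Urysohn space $\mathbb U_\delta$, the homogeneous metric space universal for finite spaces with distances in $\{1,\ldots,\delta\}$.

In this paper we show that all graphs in this part of the catalogue are pseudofinite (Theorem~\ref{thm:main}). We first describe the background and recall the classes.

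\subsection{Motivation}
Which homogeneous structures are pseudofinite is an old problem. The random graph is pseudofinite for probabilistic reasons~\cite{Fag76}, and the smoothly approximated structures for algebraic ones~\cite{CH03}. Kruckman~\cite{Kru19} pushed the probabilistic method beyond simple theories, but his examples are still $\mathrm{NSOP}_1$. See also the recent paper of Koponen~\cite{Kop26}. Cherlin~\cite{Che11} discusses the problem for the generic triangle-free graph, side by side with the classification of metrically homogeneous graphs. Triangle-free graphs with the extension property over three vertices are constructed in~\cite{Che11,EL15}.

For metric spaces a uniformly random choice is of no use, since almost all of its distances fall roughly into the upper half of the range~\cite{MT19,GHK21}. Moreover, for $\delta\geq 4$ no distance is allowed in all triangles, so amalgamation is not free, and $\mathbb U_\delta$ moves up the $\mathrm{SOP}_n$ hierarchy as $\delta$ grows~\cite{Con17}. We know of no earlier proof that $\mathbb U_\delta$ is pseudofinite for any $\delta\geq 4$. An approximate version of the problem concerns the Urysohn sphere in continuous logic (compare~\cite{GHK21}). Rounding an approximate solution does not give an exact one, because of the pairs whose distance is close to a threshold.

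Our tools come from Ramsey theory. Aranda et al.~\cite{ABH26} found the magic completion algorithm for Cherlin's classes. Hubi\v cka, Kompatscher and Kone\v cn\'y~\cite{HKK} described the obstacles to completion as an explicit family of cycles. Each long enough member has a \emph{tension}, that is, a fork on which the algorithm acts, and the family is closed under the steps of the algorithm and their inverses. We take over their cycles and this scheme of proof. The order in Section~\ref{sec:magic} is modelled on the optimality and parity lemmas of~\cite{ABH26} and on semigroup-valued metric spaces~\cite{Kon18}.

Two further ingredients are borrowed. Building a finite model from truncated descriptions of witnesses is familiar from the guarded fragment~\cite{BGO14}, and our tables are a form of $d$-ary cuckoo hashing~\cite{FPSS05}.

\subsection{The primitive 3-constrained classes}
Let $\delta,K_1,K_2,C_0,C_1$ be integers with $\delta\geq 3$, $1\leq K_1\leq K_2\leq\delta$ and $2\delta+2\leq C_0,C_1\leq 3\delta+2$, where $C_0$ is even and $C_1$ is odd. Put $C=\min(C_0,C_1)$ and $C'=\max(C_0,C_1)$. For an integer $p$, let $C_p$ be the one of $C_0,C_1$ with the parity of $p$.

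\begin{definition}[Allowed triangles]
A triangle with sides in $\{1,\ldots,\delta\}$, perimeter $p$ and shortest side $m$ is \emph{allowed} if it is metric, $p<C_p$, and, when $p$ is odd, $2K_1<p<2K_2+2m$. The degenerate triangles $(a,a,0)$ also count as allowed. We denote by $\mathcal A$ the class of finite metric spaces with distances in $\{1,\ldots,\delta\}$ all of whose triangles are allowed.
\end{definition}

\begin{theorem}[Cherlin~\cite{Che22}]\label{thm:adm}
$\mathcal A$ is an amalgamation class exactly in the following cases.
\begin{enumerate}
\item[(II)] $C=2K_1+2K_2+1\leq 2\delta+K_1$, $K_1+K_2\geq\delta$ and $K_1+2K_2\leq 2\delta-1$, and either
\begin{enumerate}
\item[(IIA)] $C'=C+1$, or
\item[(IIB)] $C'>C+1$, $K_1=K_2$ and $3K_2=2\delta-1$.
\end{enumerate}
\item[(III)] $C>2\delta+K_1$, $K_1+2K_2\geq 2\delta-1$ and $3K_2\geq 2\delta$. Moreover, $K_1+2K_2=2\delta-1$ implies $C\geq 2\delta+K_1+2$, and $C'>C+1$ implies $C\geq 2\delta+K_2$.
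\end{enumerate}
\end{theorem}

Such parameters are called \emph{admissible}. We fix them and let $\Gamma$ be the Fra\"\i ss\'e limit of $\mathcal A$. The pairs at distance $1$ make $\Gamma$ a metrically homogeneous graph. The choice $K_1=1$, $K_2=\delta$, $C=3\delta+1$ gives $\mathbb U_\delta$.

\subsection{Our results}
\begin{definition}[Extension property]
A space $(V,d)\in\mathcal A$ has the \emph{$k$-extension property} if the following holds. Let $y_1,\ldots,y_r\in V$ be distinct, $0\leq r\leq k$, and let $f_1,\ldots,f_r\in\{1,\ldots,\delta\}$ be such that all triangles $(f_i,f_j,d(y_i,y_j))$ are allowed. Then some $x\in V$ satisfies $d(x,y_i)=f_i$ for all $i$.
\end{definition}

\begin{theorem}\label{thm:main}
For all admissible parameters and every $k\geq 2$ there is a member of $\mathcal A$ with the $k$-extension property. It has at most $2^{k^{O(1)}}$ points, where the implied constant depends only on $\delta$. Consequently, $\Gamma$ is pseudofinite, both as a metric space and as a graph.
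\end{theorem}

\section{The magic semigroup}\label{sec:magic}
Put $k_1=K_1+1$ in Case~III with $K_1+2K_2=2\delta-1$, and $k_1=K_1$ otherwise. Put $k_2=K_2-1$ in Case~III with $C'>C+1$ and $C=2\delta+K_2$, and $k_2=K_2$ otherwise. By~\cite{ABH26} (see also~\cite[Section~2]{HKK}) there is a \emph{magic distance}, that is, an integer $M$ with
$$k_1\leq M\leq k_2\qquad\text{and}\qquad \delta\leq 2M\leq C-1-\delta.$$
We fix one and write $\Delta=(C-1)/2$ and $\eta=\Delta-\delta\geq 1/2$.

\begin{observation}\label{obs:par}\leavevmode
\begin{enumerate}
\item $\delta\leq k_1+k_2\leq 2\Delta-\delta$.
\item In Case~III, $2\delta-2K_2\leq k_1\leq 2\eta$. If also $C'>C+1$, then $k_2\leq 2\eta$.
\item In Case~II, $\Delta=K_1+K_2$ and $C=C_1$. In Case~IIB, $K_1=K_2=M\geq 3$ and $2\eta=M-1$.
\end{enumerate}
\end{observation}
\begin{proof}
Parts (2) and (3) restate conditions of Theorem~\ref{thm:adm}. In Case~II, part (1) follows from $K_1+K_2\geq\delta$. In Case~III, its upper bound follows from $k_1\leq 2\eta$. For the lower bound it suffices that $k_1+K_2\geq\delta+1$. This is clear if $K_2=\delta$, and otherwise follows from $k_1\geq 2\delta-2K_2$.
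\end{proof}

We call $0,\ldots,\delta$ \emph{labels}. The labels $1,\ldots,M-1$ are \emph{small letters} and $M+1,\ldots,\delta$ are \emph{large letters}. The \emph{length} $|s|$ of a letter is $s$ if it is small and $\Delta-s$ if it is large. A \emph{word} is a finite sequence of letters, and a \emph{subword} is a subsequence. We identify the label $0$ with the empty word. Until Section~\ref{sec:strings} the order of letters plays no role.

For a word $u$, let $|u|$ be its total length, $p(u)$ the sum of its letters, and $\iota(u)$ the number of its large letters. The \emph{sign} of $u$ is positive if $\iota(u)$ is even, and negative otherwise. Lengths of words of the same sign differ by integers. Put
$$(\cp(u),\rig(u))=\begin{cases}(M,k_1)&\text{if $u$ is positive,}\\(\Delta-M,\Delta-k_2)&\text{if $u$ is negative.}\end{cases}$$
The two values of $\cp$ differ by at most $\eta$, and so do those of $\rig$. Negative words have length at least $\eta$. Hence
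\begin{equation}\label{eq:cap}
\cp(uv)\leq\cp(u)+|v|\qquad\text{and}\qquad\rig(uv)\leq\rig(u)+|v|.
\end{equation}

\begin{definition}[Values]
A \emph{budget} for $u$ is a number $n\in\{|u|,|u|+1,\ldots\}$. If $n<\cp(u)$, let $\val(u,n)$ be the label which has the sign of $u$ and length $n$. Otherwise let $\val(u,n)=M$. We write $[u]=\val(u,|u|)$ and call $u$ \emph{tense} if $[u]\neq M$. For labels we put $a\oplus b=[ab]$ and $a\oplus M=M\oplus a=M$.
\end{definition}

By \eqref{eq:cap}, subwords of tense words are tense and $[uv]=[u]\oplus[v]$. The operation $\oplus$ is the magic semigroup of~\cite{HKK}.

\begin{definition}[The order]
A label $s$ is \emph{rigid} if $s<k_1$ or $s>k_2$. Equivalently, $s\neq M$ and $|s|<\rig(s)$. We write $s'\preceq s$ if one of the following holds:
\begin{enumerate}
\item $s=M$;
\item $s'\leq s<M$ or $M<s\leq s'$, and if $s$ is rigid then $s'\equiv s\pmod 2$;
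\item we are in Case~IIB, $s=M-1$ and $s'\equiv s\pmod 2$.
\end{enumerate}
A budget $n$ for $u$ is \emph{proper} if $[u]\preceq\val(u,n)$.
\end{definition}

This is a partial order, and $s'\preceq s\neq M$ implies $|s'|\leq|s|$. Labels below a rigid label are rigid, and in Case~IIB all labels except $M$ are rigid. The budget $|u|$ is always proper.

\begin{lemma}\label{lem:order}\leavevmode
\begin{enumerate}
\item If $s'\preceq s$, then $s'\oplus a\preceq s\oplus a$.
\item If $(a,b,c)$ is allowed, then $c\preceq a\oplus b$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Assume $a\neq 0$ and $s\oplus a\neq M$. In Case~IIB this excludes $s=M-1$, so $s'$ and $s$ have the same sign. Then $s'\oplus a$ has the sign of $s\oplus a$ and is shorter by $|s|-|s'|$. If $s\oplus a$ is rigid, then so is $s$ by \eqref{eq:cap}, and this difference is even.

(2) Assume that $a,b$ are letters and $s=a\oplus b\neq M$. Put $p=a+b+c$.

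If both are small, then $c\leq s=a+b$. If $s$ is rigid and $c\not\equiv s$, then $p$ is odd and $p\leq 2k_1-3<2K_1$, which is not allowed.

If $a$ is large and $b$ is small, then $c\geq s=a-b$. If $s$ is rigid and $c\not\equiv s$, then $p$ is odd and $p\geq 2k_2+3+2b>2K_2+2b$, which is not allowed.

If both are large, then $2\eta\leq s=C-1-a-b<M$. By Observation~\ref{obs:par}, in Case~III this forces $C'=C+1$ and $s$ is not rigid, so $c\leq s$ suffices and holds. In Case~II suppose that $s$ is rigid and $c\not\equiv s$. Then $p$ is odd, so $c\leq s<K_1$. But $p<2K_2+2c$ gives $c>2K_1-s$, a contradiction. This finishes Case~IIA, where always $c\leq s$, and Case~IIB, where $s=M-1$.
\end{proof}

A \emph{step} replaces a tense subword $v$ of a word by a word $v'$ with $[v']\preceq[v]$.

\begin{lemma}\label{lem:budget}
Let $m$ be a proper budget for $u$.
\begin{enumerate}
\item If $m'\leq m$ is proper for $u$, then $\val(u,m')\preceq\val(u,m)$.
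\item If $n$ is proper for $v$, then $m+n$ is proper for $uv$, and $\val(uv,m+n)=\val(u,m)\oplus\val(v,n)$.
\item If $u'$ arises from $u$ by a step, then $m$ is proper for $u'$ and $\val(u',m)\preceq\val(u,m)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), if $\val(u,m)$ is rigid then both values have the parity of $[u]$, and otherwise there is nothing to check. The equality in (2) follows from \eqref{eq:cap}, and properness then follows from Lemma~\ref{lem:order}(1).

In (3) we have $[u']\preceq[u]$ and $|u'|\leq|u|$. If the sign is unchanged, so is the value. Otherwise we are in Case~IIB and the replaced subword has value $M-1$. All lengths are then integers and both values of $\cp$ equal $M$. Either $m\geq M$ and both values are $M$, or $m=M-1$ and $[u']\preceq M+1=\val(u',m)\preceq M-1=\val(u,m)$.
\end{proof}

\begin{observation}\label{obs:words}
Let $n$ be proper for $u$ and let $e=\val(u,n)\neq M$.
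\begin{enumerate}
\item We have $\iota(u)\leq 1$ in Case~III if $e$ is rigid or $C'>C+1$, and in Case~IIB if $e\neq M-1$.
\item If $e$ is rigid, then $p(u)\equiv e\pmod 2$.
\end{enumerate}
\end{observation}
\begin{proof}
In each situation of (1), Observation~\ref{obs:par} and \eqref{eq:cap} give $n<2\eta$ for positive $u$ and $n<3\eta$ for negative $u$. For (2), $e\equiv[u]$ by properness. Also $[u]\equiv p(u)$ whenever $\iota(u)\leq 1$ or $\Delta$ is an integer, which covers Cases~III and~II.
\end{proof}

\section{Proof strategy}
The last sentence of Theorem~\ref{thm:main} follows from the rest. Indeed, the theory of $\Gamma$ is axiomatised by the universal axioms of $\mathcal A$ and the $k$-extension properties. The triangles $(1,s-1,s)$ are allowed. So in any space with the $2$-extension property the metric is the path metric of the graph of distance~$1$, and each distance is defined in that graph by a fixed formula.

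The points of our space will be binary strings of a fixed length. A new point $x$ over $y_1,\ldots,y_k$ has no room to store all the $y_i$, so it stores only some of their bits. It then also points to every other string with those bits. The distance of two strings is the best value of a walk which follows such pointers from both ends until they meet. Following a pointer is an inverse step in the sense of~\cite{HKK}: it replaces an edge by a fork.

We need three things. First, these walks must be closed under steps, so that a tense fork with apex $x$ creates no new distance. For this $x$ keeps one table for each budget. The table for budget $n$ has to describe only the tables for larger budgets, which are smaller, and so the requirement is not circular. Second, there must be no forbidden cycle. Using tensions, we contract such a cycle to a loop at one point. Third, $x$ must have no unwanted walk to the $y_i$ or to itself. The absence of a walk is certified by polylogarithmically many bits, and these fit even into the smallest table.

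\section{Forbidden cycles}\label{sec:cycles}
\begin{definition}[Threshold]
Let $u$ be a word, $\iota=\iota(u)$ and $p=p(u)$. Outside Case~IIB put
$$\theta(u)=\begin{cases}
\Delta&\text{if $\iota=1$, or if $\iota$ is odd and $C'=C+1$,}\\
3\Delta-C_p+1&\text{if $\iota=3$ and $C'>C+1$,}\\
2K_1&\text{if $p$ is odd and $\iota=0$,}\\
2\Delta-2K_2&\text{if $p$ is odd, and $\iota=2$ or (in Case~IIA) $\iota\geq 2$ is even.}
\end{cases}$$
In Case~IIB put
$$\theta(u)=\begin{cases}
2M&\text{if $p$ is odd,}\\
2M-1&\text{if $p$ is even and $\iota=1$,}\\
3\Delta-C_0+1&\text{if $p$ is even and $\iota=3$.}
\end{cases}$$
In all remaining situations put $\theta(u)=0$.
\end{definition}

The inequality $|u|<\theta(u)$ is a rewriting of the inequalities in~\cite{HKK} which define non-metric cycles, $C$-, $C_0$- and $C_1$-cycles, and $K_1$- and $K_2$-cycles. We need them with budgets in place of lengths, so we prove the required properties directly. Note that $2\Delta-2K_2=2K_1$ in Case~II.

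\begin{lemma}\label{lem:allowed}
If $(a,b,c)$ is allowed and no side is $M$, then $|abc|\geq\theta(abc)$.
\end{lemma}
\begin{proof}
Let $p=a+b+c$. If $\iota=1$, the triangle inequality gives $|abc|\geq\Delta$. If $\iota=3$, then $|abc|=3\Delta-p\geq 3\Delta-C_p+1$, and $|abc|\geq\Delta$ when $C'=C+1$ or $C_p=C$. Let $p$ be odd. If $\iota=0$, then $|abc|=p>2K_1$. If $a,b$ are large and $c$ is small, then $a+b<2K_2+c$, so $|abc|>2\Delta-2K_2$.
\end{proof}

\begin{lemma}[Tension]\label{lem:tension}
Let $m,n$ be proper budgets for $u,v$ with $m+n<\theta(uv)$. Then, after possibly exchanging $(u,m)$ and $(v,n)$, we have $\val(u,m)\neq M$, and $\theta(u'v)=\theta(uv)$ for every word $u'$ with $[u']\preceq\val(u,m)$.
\end{lemma}
\begin{proof}
Put $\iota=\iota(uv)$ and $p=p(uv)$. We first exclude Case~IIB.

If the first line of the definition applies, then $\cp(u)+\cp(v)=\Delta$, so we may assume that $\val(u,m)\neq M$. The word $u'$ has the sign of $u$. If $C'>C+1$, then $\iota(u')=\iota(u)$ by Observation~\ref{obs:words}.

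For the other lines it is enough to show that one of the two values is rigid. By Observation~\ref{obs:words} the replacement then preserves the parities of $p$ and $\iota$, and in Case~III it preserves $\iota$. In Case~IIA, and in Case~III with $\iota=0$ or $\iota(u)=\iota(v)=1$, we have $\theta(uv)\leq\rig(u)+\rig(v)$ and are done. The remaining possibilities are in Case~III. We use Observation~\ref{obs:par} and the fact that $\theta(uv)\leq\Delta$ when $\iota=3$.
\begin{itemize}
\item If $\iota(u)=0$ and $\iota(v)=2$, then $m<2\Delta-2K_2-2\eta=2\delta-2K_2\leq k_1$.
\item If $\iota(u)=0$ and $\iota(v)=3$, then $m<\Delta-3\eta=\delta-2\eta\leq\delta-k_2\leq k_1$.
\item If $\iota(u)=1$ and $\iota(v)=2$, then $m<\Delta-2\eta\leq\Delta-k_2$.
\end{itemize}

Now consider Case~IIB. If $p$ is odd, we may assume that $m<M$, and the replacement preserves the parity of $p$. If $p$ is even, then $m+n\leq 2M-2$ and $\iota\in\{1,3\}$. Since $2\eta=M-1$ and $3\eta\geq M$, we may assume that either $\iota(u)=0$ and $m\leq M-2$, or $\iota(u)=1$ and $m\leq M-1$. The replacement then preserves $\iota$ and the parity of $p$.
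\end{proof}

\begin{lemma}\label{lem:pair}
Let $m,n$ be proper budgets for $u,v$. If $\val(u,m)$ and $\val(v,n)$ are incomparable, then $m+n<\theta(uv)$.
\end{lemma}
\begin{proof}
Neither value is $M$. We use Observation~\ref{obs:words}. In Case~IIB we have $m+n\leq 2M-2$, which suffices if $p(uv)$ is odd. If it is even, the values have the same parity. So they have opposite signs, neither is $M-1$, and $\iota(uv)=1$.

In the other cases, values of opposite signs give $m+n<\Delta=\theta(uv)$. Incomparable values of the same sign are rigid and have different parities, so $p(uv)$ is odd. If they are positive, then $m+n\leq 2k_1-3<2K_1$. If they are negative, then $m+n\leq 2\Delta-2k_2-3<2\Delta-2K_2$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $(a,b,c)$ be a triangle with sides in $\{1,\ldots,\delta\}$ which is not allowed, and in which each side is $\preceq$ the $\oplus$-sum of the other two. Then no side is $M$. If $u_a,u_b,u_c$ are words with proper budgets $|a|,|b|,|c|$ and values $a,b,c$, then $|abc|<\theta(u_au_bu_c)$.
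\end{lemma}
\begin{proof}
Put $p=a+b+c$ and $u=u_au_bu_c$. We obtain $\iota(u)$ and the parity of $p(u)$ from Observation~\ref{obs:words}.

\emph{Suppose that $a>b+c$.} If $b+c<M$, then $a\preceq b+c$ is possible only in Case~IIB with $a$ large. Otherwise $a$ is large as well. If $b\geq M$, then $c$ is small and $a\oplus c=a-c>b$ is large, contradicting $b\preceq a\oplus c$. Hence $b$, and likewise $c$, is small, and $|abc|<\Delta$. This suffices except in Case~IIB with $p$ even. There $|abc|\leq 2M-2$. Also $b\neq M-1$, as otherwise $a-c\geq M+1$ and $b\not\preceq a\oplus c$. Likewise $c\neq M-1$, so $\iota(u)=1$ and we are done.

\emph{Suppose that $p\geq C_p$.} If $c\leq M$, then $a+b\geq C-M>\delta+M$. So $a,b$ are large and $a\oplus b=C-1-a-b<c$, contradicting $c\preceq a\oplus b$. Hence all sides are large, and $|abc|\leq 3\Delta-C_p<\Delta$. This suffices if $C'=C+1$. Otherwise all sides are rigid (in Case~III they are at least $2\eta+1>k_2$), so $\iota(u)=3$ and $p(u)\equiv p$, which again suffices.

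From now on the triangle is metric, $p<C_p$ and $p$ is odd. \emph{If $p<2K_1$}, then all sides are less than $K_1$, hence small and rigid, and $\theta(u)=2K_1>|abc|$.

\emph{Finally let $a+b>2K_2+c$}, where $c$ is the shortest side. The triangle inequality gives $a,b>K_2$. In Case~III we have $c<2\delta-2K_2\leq k_1$. In Case~II we have $2K_2+2c+1\leq p<C$, so $c<K_1$. Thus all sides are rigid, $c$ is small, and $|abc|<2\Delta-2K_2=\theta(u)$.
\end{proof}

\section{Strings and matches}\label{sec:strings}
Fix $k\geq 2$ and put $N=2\Delta$ and $R=2N$. All values of $\theta$ and $\cp$ are at most $N$, and a word of length at most $N$ has at most $R$ letters. An \emph{arrow} is a pair consisting of an index in $\{1,\ldots,k\}$ and a letter. Greek letters $\alpha,\beta,\gamma,\kappa,\lambda,\mu$ denote sequences of arrows of total length at most $N$. All notation for words applies to them through their letters. Constants in $O(\cdot)$ depend only on $\delta$.

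We use a set of $L=2^{w-2}$ \emph{positions}, where $w$ is chosen below. A \emph{literal} is either a pair $(q,\varepsilon)$, where $q$ is a position and $\varepsilon\in\{0,1\}$, or the symbol $\bot$. The literals $(q,0)$ and $(q,1)$ are \emph{opposite}. A \emph{string} is a set which has exactly one literal at each position and does not contain $\bot$. We give each literal its own code of $w$ bits and reserve one more code for a blank.

The positions are divided into disjoint blocks and are given \emph{levels}.
\begin{itemize}
\item The \emph{name} consists of $w$ positions of level $N+1$.
\item For each arrow $h$ and each $n\in\{\frac12,1,\ldots,N\}$ there is a \emph{table} $T(h,n)$. It has $2s_n$ \emph{slots}, each consisting of $w$ positions of level $n$.
\item The remaining positions have level $0$.
\end{itemize}
Let $L_n$ be the number of positions of level greater than $n$. We put $s_n=(kw)^AL_n$, where the constant $A=A(\delta)$ is fixed in Section~\ref{sec:ext}. This defines the sizes by downward induction on $n$. The name and the tables take up $(kw)^{O(1)}$ positions. We can therefore choose $w$ so that they fit and $L=k^{O(1)}$.

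In each table we assign to every literal at most $2w$ slots, its \emph{addresses}, so that any $s_n$ literals have distinct representatives among their addresses. To see that this is possible, choose $2w$ addresses for each literal independently at random. Hall's condition fails with probability at most $\sum_{r\geq 1}(2^w\cdot 2s_n\cdot 2^{-2w})^r\leq\sum_{r\geq 1}4^{-r}<1$. To \emph{store} a set of at most $s_n$ literals in a table means to write their codes into distinct addresses and blanks into all other slots.

\begin{definition}[Cells]
Let $X$ be a set of literals. The \emph{cell} $X_h^n$ contains a literal $\ell$ if $X$ contains the $w$ literals which spell the code of $\ell$ in one of its addresses, in some table $T(h,n')$ with $n'\geq n$. It also contains $\bot$ if $X$ does.

An \emph{iterated cell of $X$ along} a sequence of arrows is obtained by taking cells for these arrows in turn, at arbitrary levels. Along the empty sequence it is $X$ itself. We call $X$ \emph{tidy} if none of its iterated cells contains opposite literals.
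\end{definition}

Cells grow with $X$ and shrink as $n$ grows. Subsets and cells of tidy sets are tidy, and a cell of a tidy set $X$ has at most $|X|$ elements. Two sets \emph{agree at level $n$} if neither contains $\bot$ and they do not contain opposite literals at any position of level at least $n$.

\begin{definition}[Matching]\label{def:match}
Let $X,Z$ be tidy and $|\alpha\beta|\leq n\leq N$. Let $n^\circ$ be the largest proper budget for $\alpha\beta$ which is at most $n$. We write $X\mt\alpha\beta n Z$ if all of the following hold:
\begin{enumerate}
\item if $\alpha=h\alpha_2$, then $X_h^{n^\circ}\mt{\alpha_2}\beta{n^\circ-|h|}Z$;
\item if $\beta=h\beta_2$, then $X\mt\alpha{\beta_2}{n^\circ-|h|}Z_h^{n^\circ}$;
\item if $\alpha=\beta=\emp$, then $X$ and $Z$ agree at level $n^\circ$.
\end{enumerate}
\end{definition}

The definition is symmetric in $(X,\alpha)$ and $(Z,\beta)$. By induction, the relation survives shrinking $X$ or $Z$ and increasing $n$. We use this monotonicity without mention. When unwound, the definition says that for every interleaving of $\alpha$ and $\beta$, an iterated cell of $X$ along $\alpha$ agrees with an iterated cell of $Z$ along $\beta$. All levels involved depend only on $\alpha$, $\beta$, $n$ and the interleaving.

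For a set $J$ of positions, let $X|J$ consist of the literals of $X$ at positions in $J$, together with $\bot$ if $\bot\in X$. Let $J^+$ consist of $J$ and the positions of all addresses of $\bot$ and of the literals at positions in $J$. Write $J^{+r}$ for the $r$-th iterate. Then $X_h^n|J$ depends only on $X|J^+$. Applying this to an interleaving which fails gives the following.

\begin{lemma}\label{lem:local}
Suppose that $X\mt\alpha\beta n Z$ fails. Then it also fails for $X|J^{+R}$ and $Z|J^{+R}$, where $J$ is either empty or consists of one position. That position occurs both in an iterated cell of $X$ along $\alpha$ and in an iterated cell of $Z$ along $\beta$.\qed
\end{lemma}

\begin{lemma}[Shrinking]\label{lem:shrink}
Let $P,Y$ be tidy, and let $J$ contain all positions which occur in iterated cells of $P$ along at most $R$ arrows. Suppose that for every tidy $Q$,
$$Y\mt\alpha\beta n Q\quad\text{implies}\quad P\mt\gamma{\beta\alpha'}{n'}Q.$$
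Then the same is true with $Y|J^{+2R}$ in place of $Y$.
\end{lemma}
\begin{proof}
Let $Q$ be tidy and suppose that the right-hand side fails. We find $Q'\subseteq Q$ for which it still fails, and whose iterated cells along $\beta$ have all their positions in $J^{+R}$.

Fix a failing interleaving, and let $Q=Q_0,\ldots,Q_r$ be the successive cells along $\beta\alpha'$. If the last cell on the side of $P$ contains $\bot$, take $Q'=\emp$. Otherwise the failure is caused by one literal $\ell\in Q_r$, which is $\bot$ or has its position in $J$. Put $S_r=\{\ell\}$. Given $S_i\subseteq Q_i$, form $S_{i-1}\subseteq Q_{i-1}$ by taking one reason for each member of $S_i$. A reason is the $w$ literals of a slot which spells that member, or $\bot$ itself if $\bot$ was inherited. Put $Q'=S_0$. The same interleaving fails for $Q'$.

Slots are disjoint and $Q_{i-1}$ has no opposite literals, so every cell of $S_{i-1}$ is contained in $S_i$. The positions of $S_i$ lie in $J^{+(r-i)}$. Hence $Q'$ is as required.

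By the assumption, $Y\mt\alpha\beta n Q'$ fails. By Lemma~\ref{lem:local} it fails for $Y|J^{+2R}$ and $Q'$, and therefore for $Y|J^{+2R}$ and $Q$.
\end{proof}

\section{Good strings}
A \emph{match} from $X$ to $Z$ is a triple $(\alpha,\beta,n)$ such that $n$ is proper for $\alpha\beta$ and $X\mt\alpha\beta n Z$. Its \emph{word} is $\alpha\beta$ and its \emph{value} is $\val(\alpha\beta,n)$.

\begin{definition}[Good strings]
A tidy string $x$ is \emph{good} if it has the following properties, where $B,Q$ range over tidy sets.
\begin{enumerate}[label=(G\arabic*)]
\item For some sequences $\gamma$ a tidy string $t_\gamma(x)$ is defined, with $t_\emp(x)=x$ and $t_\gamma(x)\mt\emp\gamma{|\gamma|}x$. If $B\mt\emp\gamma m x$, then $t_\gamma(x)$ is defined and contains all literals of $B$ of level greater than $m$.
\item Whenever $\gamma\alpha$ is tense, there are $\gamma',\alpha'$ with $[\gamma'\alpha']\preceq[\gamma\alpha]$ such that for all $B,Q,\mu,\beta$ and all $m,n$ with $m+n\leq N$,
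$$B\mt\mu\gamma m x\ \text{ and }\ x\mt\alpha\beta n Q\quad\text{imply}\quad B\mt{\mu\gamma'}{\beta\alpha'}{m+n}Q.$$
\item Every match $(\alpha,\beta,n)$ from $x$ to $x$ satisfies $n\geq\theta(\alpha\beta)$.
\end{enumerate}
Let $V$ be the set of good strings. For each of them we fix the strings $t_\gamma(x)$.
\end{definition}

Clearly $|V|\leq 2^L=2^{k^{O(1)}}$. By Lemma~\ref{lem:budget}, (G2) turns two matches into a match. Its word arises from their concatenation by a step.

\begin{lemma}\label{lem:nocycle}
Let $x_1,\ldots,x_r\in V$, and let $(\alpha_i,\beta_i,n_i)$ be a match from $x_i$ to $x_{i+1}$, with indices taken modulo $r$. If $u$ is the concatenation of their words, then $\sum n_i\geq\theta(u)$.
\end{lemma}
\begin{proof}
For $r=1$ this is (G3). Take a counterexample with $r\geq 2$ minimal. The forks $v=\beta_r\alpha_1$ at $x_1$ and $\beta_1\alpha_2$ at $x_2$ are disjoint subwords of $u$. Let $\bar v$ be the complement of $v$, and apply Lemma~\ref{lem:tension} to $(v,|v|)$ and $(\bar v,|\bar v|)$.

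If the lemma selects $v$, then $v$ is tense and we apply (G2) at $x_1$. If it selects $\bar v$, then the fork at $x_2$ is tense and we apply (G2) at $x_2$. By Lemma~\ref{lem:order}(1), this replaces $\bar v$ by a word of value $\preceq[\bar v]$. Either way we obtain $r-1$ matches with the same total budget and the same threshold, a contradiction.
\end{proof}

By Lemmas~\ref{lem:pair} and~\ref{lem:nocycle}, the values of the matches between two good strings $x,z$ are pairwise comparable. Let $d(x,z)$ be the $\preceq$-least of them, or $M$ if there is no match.

\begin{lemma}\label{lem:inA}
$(V,d)\in\mathcal A$.
\end{lemma}
\begin{proof}
The function $d$ is symmetric. The only match of value $0$ is $(\emp,\emp,0)$, so $d(x,z)=0$ if and only if $x=z$.

Next, $d(x,z)\preceq d(x,y)\oplus d(y,z)$. Indeed, assume that the right-hand side is not $M$, and take matches which attain $d(x,y)$ and $d(y,z)$. The concatenation of their words is tense, hence so is their fork at $y$. Now apply (G2) and Lemma~\ref{lem:budget}.

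If some triangle of $V$ were not allowed, then by Lemma~\ref{lem:triangle} the matches attaining its sides would contradict Lemma~\ref{lem:nocycle}.
\end{proof}

\section{One-point extensions}\label{sec:ext}
In this section we fix distinct $y_1,\ldots,y_r\in V$, where $0\leq r\leq k$, and $f_1,\ldots,f_r\in\{1,\ldots,\delta\}$ such that all triangles $(f_i,f_j,d(y_i,y_j))$ are allowed. We construct a good string $x$ with $d(x,y_i)=f_i$. The case $r=0$ shows that $V$ is non-empty. If $f_i\neq M$, we call the arrow $(i,f_i)$ \emph{live} and denote it simply by $i$. All other arrows are \emph{dead}.

For $n\in\{\frac12,1,\ldots,N\}$, let $J_n$ consist of
\begin{enumerate}[label=(\alph*)]
\item all positions of level greater than $n$;
\item the positions which occur in iterated cells, along at most $R$ arrows, of the sets $(t_\gamma(y_i))_h^{n'}$, for all $i,\gamma,h$ and all $n'>n$;
\item the position given by Lemma~\ref{lem:local}, if any, for each relation $y_i\mt\alpha\beta m y_j$ with $m$ proper which fails.
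\end{enumerate}
There are $k^{O(1)}$ sets in (b), each of size at most $L_n$, and $k^{O(1)}$ positions in (c). Passing from a non-empty $J$ to $J^+$ multiplies its size by at most $(kw)^{O(1)}$. None of these constants depends on $A$. We can therefore fix $A$ so that $|J_n^{+2R}|\leq s_n$, and so that there are at most $(kw)^A<2^w$ strings $t_\gamma(y_i)$.

We now define $x$. Its name differs from the names of all the strings $t_\gamma(y_i)$. For a live arrow $i$, the table $T(i,n)$ stores $y_i|J_n^{+2R}$. The tables of dead arrows store $\{\bot\}$. Positions of level $0$ are filled with zeros. Thus for live $i$,
\begin{equation}\label{eq:cell}
y_i|J_n^{+2R}\subseteq x_i^n\subseteq y_i,
\end{equation}
and the cells of dead arrows are $\{\bot\}$. In particular, $x$ is tidy. In any relation $\mt\alpha\beta n$ which holds, the sequence on the side of $x$ is empty or starts with a live arrow. By (c) and \eqref{eq:cell},
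\begin{equation}\label{eq:neg}
x_i^n\mt\alpha\beta m y_j\ \text{ or }\ x_i^n\mt\alpha\beta m x_j^{n'}\quad\text{implies}\quad y_i\mt\alpha\beta m y_j.
\end{equation}

\begin{lemma}\label{lem:g1}
The string $x$ satisfies (G1) with $t_{i\gamma}(x)=t_\gamma(y_i)$ for live $i$.
\end{lemma}
\begin{proof}
Everything is clear for the empty sequence. The relation $t_{i\gamma}(x)\mt\emp{i\gamma}{|i\gamma|}x$ follows from (G1) for $y_i$ and $x_i^n\subseteq y_i$.

Suppose that $B\mt\emp{i\gamma}m x$, where we may assume that $m$ is proper. Let $B'$ be the set of literals of $B$ of level greater than $m$. Then $B'\mt\emp\gamma{m-|f_i|}x_i^m$. By (a), \eqref{eq:cell} and Lemma~\ref{lem:local}, the same holds with $y_i$ in place of $x_i^m$. So (G1) for $y_i$ gives $B'\subseteq t_\gamma(y_i)$.
\end{proof}

We abbreviate $t_\gamma(x)$ to $t_\gamma$.

\begin{lemma}\label{lem:g2}
The string $x$ satisfies (G2).
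\end{lemma}
\begin{proof}
Let $\gamma\alpha$ be tense. If $\gamma$ or $\alpha$ is empty or starts with a dead arrow, put $(\gamma',\alpha')=(\alpha,\gamma)$. In the case of a dead arrow there is nothing to prove.

Otherwise $\gamma=j\gamma_2$ and $\alpha=i\alpha_2$ with $i,j$ live. By Lemma~\ref{lem:order}(2), $d(y_j,y_i)\preceq f_j\oplus f_i\neq M$. So there is a match $(\kappa,\lambda,n_0)$ from $y_j$ to $y_i$ with $[\kappa\lambda]\preceq f_j\oplus f_i$ and $n_0\leq|f_i|+|f_j|$. Then $[\gamma_2\kappa\lambda\alpha_2]\preceq[\gamma\alpha]$, so $\gamma_2\kappa$ is tense. Let $(\gamma'',\kappa')$ be the pair which (G2) for $y_j$ assigns to $(\gamma_2,\kappa)$. For the same reason $\lambda\kappa'\alpha_2$ is tense. Let $(\lambda'',\alpha')$ be the pair which (G2) for $y_i$ assigns to $(\lambda\kappa',\alpha_2)$, and put $\gamma'=\gamma''\lambda''$. Then $[\gamma'\alpha']\preceq[\gamma\alpha]$. The two applications of (G2) show that, for all tidy $B,Q$, all $\mu,\beta$ and $m+n\leq N$,
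\begin{equation}\label{eq:star}
B\mt\mu{\gamma_2}{m-|f_j|}y_j\ \text{ and }\ y_i\mt{\alpha_2}\beta{n-|f_i|}Q\quad\text{imply}\quad B\mt{\mu\gamma'}{\beta\alpha'}{m+n}Q.
\end{equation}

We now prove (G2) for $x$ by induction on the number of arrows in $\mu\beta$. Assume that $B\mt\mu\gamma m x$ and $x\mt\alpha\beta n Q$. Neither $B$ nor $Q$ contains $\bot$. We may take $m$ and $n$ proper, and then $m+n$ is proper for $\mu\gamma'\beta\alpha'$ by Lemma~\ref{lem:budget}. We check the clauses of Definition~\ref{def:match}.

\emph{Clause (1) with $\mu=h\mu_2$.} We have $B_h^{m+n}\subseteq B_h^m$ and $B_h^m\mt{\mu_2}\gamma{m-|h|}x$, so the induction hypothesis applies.

\emph{Clause (1) with $\mu=\emp$ and $\gamma'=h\gamma'_2$.} Here $\alpha\neq\emp$, so $n>0$. By Lemma~\ref{lem:g1}, $B_h^{m+n}$ is contained in $P=(t_\gamma)_h^{m+n}$. It is therefore enough to show that
\begin{equation}\label{eq:goal}
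P\mt{\gamma'_2}{\beta\alpha'}{m+n-|h|}Q.
\end{equation}
If $\gamma=\emp$, then $\gamma'=\alpha$, $\alpha'=\emp$ and $P\subseteq x_h^n$, so \eqref{eq:goal} follows from $x\mt\alpha\beta n Q$.

Let $\gamma\neq\emp$, so that $m>0$. Apply \eqref{eq:star} with $t_\gamma=t_{\gamma_2}(y_j)$ in place of $B$, and then clause (1). This shows that \eqref{eq:goal} holds for \emph{every} tidy $Q$ with $y_i\mt{\alpha_2}\beta{n-|f_i|}Q$. Since $m+n>n$, the set $P$ is one of those listed in (b) for $J_n$. By Lemma~\ref{lem:shrink} and \eqref{eq:cell}, the relation \eqref{eq:goal} holds for every tidy $Q$ with $x_i^n\mt{\alpha_2}\beta{n-|f_i|}Q$. Our $Q$ has this property, because $x\mt\alpha\beta n Q$.

\emph{Clause (2)} is proved in the same way with the two sides exchanged. It uses \eqref{eq:star} with $t_\alpha$ in place of $Q$, and the table $T(j,m)$.

\emph{Clause (3).} Here $\mu=\beta=\gamma'=\alpha'=\emp$. If $\gamma=\alpha=\emp$, then the literals of $B$ and $Q$ of level at least $m+n$ all belong to $x$. Otherwise $\gamma$ and $\alpha$ are both non-empty, so $m,n>0$. By Lemma~\ref{lem:g1} these literals belong to $t_\gamma$ and $t_\alpha$ respectively. The strings $t_\gamma$ and $t_\alpha$ agree at level $m+n$ by \eqref{eq:star}.
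\end{proof}

\begin{lemma}\label{lem:g3}
The string $x$ satisfies (G3).
\end{lemma}
\begin{proof}
Suppose that $(\alpha,\beta,n)$ is a match from $x$ to $x$ with $n<\theta(\alpha\beta)$. Then $\alpha\beta\neq\emp$. If one of $\alpha,\beta$ were empty, then by Lemma~\ref{lem:g1} the name of $x$ would be the name of some $t_\gamma(y_i)$. So $\alpha=i\alpha_2$ and $\beta=j\beta_2$ with $i,j$ live. By Definition~\ref{def:match} and \eqref{eq:neg}, there is a match $(\alpha_2,\beta_2,n_2)$ from $y_i$ to $y_j$ with $n_2\leq n-|f_i|-|f_j|$. Put $s=d(y_i,y_j)$, and apply Lemma~\ref{lem:tension} to $(f_if_j,|f_if_j|)$ and $(\alpha_2\beta_2,n_2)$.

If it selects the first pair, then $s\preceq f_i\oplus f_j\neq M$. Take a match from $y_j$ to $y_i$ of value $s$. Together with $(\alpha_2,\beta_2,n_2)$ it has total budget at most $n$ and threshold $\theta(\alpha\beta)$. This contradicts Lemma~\ref{lem:nocycle}.

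If it selects the second pair, then $s\preceq\val(\alpha_2\beta_2,n_2)\neq M$. Hence $|f_if_js|\leq n<\theta(f_if_js)$, which contradicts Lemma~\ref{lem:allowed}.
\end{proof}

Thus $x\in V$.

\begin{lemma}\label{lem:dist}
$d(x,y_j)=f_j$ for every $j$.
\end{lemma}
\begin{proof}
If $f_j\neq M$, then $(j,\emp,|f_j|)$ is a match from $x$ to $y_j$ of value $f_j$, by \eqref{eq:cell}. It remains to show that every match $(\alpha,\beta,n)$ from $x$ to $y_j$ has value $\succeq f_j$.

By (G1) for $y_j$ and the choice of the name, $\alpha\neq\emp$. So $\alpha=i\alpha_2$ with $i$ live. By \eqref{eq:neg} there is a match $(\alpha_2,\beta,n_2)$ from $y_i$ to $y_j$ with $n_2\leq n-|f_i|$. Lemmas~\ref{lem:order} and~\ref{lem:budget} give
$$f_j\preceq f_i\oplus d(y_i,y_j)\preceq f_i\oplus\val(\alpha_2\beta,n_2)=\val(\alpha\beta,|f_i|+n_2)\preceq\val(\alpha\beta,n).\qedhere$$
\end{proof}

By Lemmas~\ref{lem:inA} and~\ref{lem:dist}, $(V,d)$ is a member of $\mathcal A$ with the $k$-extension property. This proves Theorem~\ref{thm:main}.

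\section{Urysohn spaces}
We finish with two consequences for $\mathbb U_\delta$. Recall that a theory has $\mathrm{SOP}_n$, where $n\geq 3$, if some definable relation on tuples has an infinite chain and no directed cycle of length $n$.

\begin{corollary}
For every $n\geq 3$ there is a pseudofinite homogeneous structure in a finite binary language whose theory has $\mathrm{SOP}_n$.
\end{corollary}
\begin{proof}
Take $\mathbb U_n$. That it has $\mathrm{SOP}_n$ is known~\cite{Con17}, and we recall why. Relate $(x^0,\ldots,x^{n-1})$ to $(y^0,\ldots,y^{n-1})$ if $d(x^s,y^{s+1})=1$ for all $s<n-1$ and $d(x^{n-1},y^0)=n$. A directed $n$-cycle would give a non-metric cycle. For a chain, join $a_i^s$ to $a_j^{s+1}$ whenever $i<j$, and truncate the path metric at $n$.
\end{proof}

This cannot be improved to the strict order property. In an $\omega$-categorical structure, a definable partial order with arbitrarily long chains gives a sentence with no finite model.

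\begin{corollary}
The Urysohn sphere is pseudofinite in the sense of continuous logic.
\end{corollary}
\begin{proof}
Take the space given by Theorem~\ref{thm:main} for $\mathbb U_\delta$ and $k$, and divide its distances by $\delta$. Let $f_1,\ldots,f_r\in[0,1]$ be the distances of a one-point metric extension of at most $k$ of its points. The integers $\max(1,\lceil\delta f_i\rceil)$ describe a one-point extension in the original scale. So the $f_i$ are realised up to an error of $1/\delta$. As $k$ and $\delta$ tend to infinity, these spaces satisfy the approximate extension axioms, which axiomatise the Urysohn sphere~\cite{Usv08}.
\end{proof}

We record this approximate statement only as a by-product and claim no priority for it.

\begin{remark*}
Theorem~\ref{thm:main} does not cover the whole catalogue. We have not treated the bipartite and antipodal graphs, nor the classes with Henson constraints. We also do not know whether the number of points can be brought down to $2^{O(k)}$.
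\end{remark*}

\begin{thebibliography}{FPSS05}
\bibitem[ABH+26]{ABH26} A.~Aranda, D.~Bradley-Williams, J.~Hubi\v cka, M.~Karamanlis, M.~Kompatscher, M.~Kone\v cn\'y, and M.~Pawliuk. Ramsey expansions of metrically homogeneous graphs. \emph{European J. Combin.}, 132:104255, 2026.
\bibitem[BGO14]{BGO14} V.~B\'ar\'any, G.~Gottlob, and M.~Otto. Querying the guarded fragment. \emph{Log. Methods Comput. Sci.}, 10(2), 2014.
\bibitem[CH03]{CH03} G.~Cherlin and E.~Hrushovski. \emph{Finite structures with few types}. Princeton University Press, 2003.
\bibitem[Che11]{Che11} G.~Cherlin. Two problems on homogeneous structures, revisited. In \emph{Model theoretic methods in finite combinatorics}, Contemp. Math. 558. AMS, 2011.
\bibitem[Che22]{Che22} G.~Cherlin. \emph{Homogeneous ordered graphs, metrically homogeneous graphs, and beyond}. Two volumes. Cambridge University Press, 2022.
\bibitem[Con17]{Con17} G.~Conant. Neostability in countable homogeneous metric spaces. \emph{Ann. Pure Appl. Logic}, 168, 2017.
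\bibitem[EL15]{EL15} C.~Even-Zohar and N.~Linial. Triply existentially complete triangle-free graphs. \emph{J. Graph Theory}, 78, 2015.
\bibitem[Fag76]{Fag76} R.~Fagin. Probabilities on finite models. \emph{J. Symb. Log.}, 41, 1976.
\bibitem[FPSS05]{FPSS05} D.~Fotakis, R.~Pagh, P.~Sanders, and P.~Spirakis. Space efficient hash tables with worst case constant access time. \emph{Theory Comput. Syst.}, 38, 2005.
\bibitem[GHK21]{GHK21} I.~Goldbring, B.~Hart, and A.~Kruckman. The almost sure theory of finite metric spaces. \emph{Bull. Lond. Math. Soc.}, 53, 2021.
\bibitem[HKK18]{HKK} J.~Hubi\v cka, M.~Kompatscher, and M.~Kone\v cn\'y. Forbidden cycles in metrically homogeneous graphs. arXiv preprint, 2018.
\bibitem[Kon18]{Kon18} M.~Kone\v cn\'y. Semigroup-valued metric spaces. Master's thesis, arXiv:1810.08963.
\bibitem[Kop26]{Kop26} V.~Koponen. A characterization of the finite model property for $\omega$-categorical theories. arXiv:2610.16163, 2026.
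\bibitem[Kru19]{Kru19} A.~Kruckman. Disjoint $n$-amalgamation and pseudofinite countably categorical theories. \emph{Notre Dame J. Form. Log.}, 60, 2019.
\bibitem[MT19]{MT19} D.~Mubayi and C.~Terry. Discrete metric spaces: structure, enumeration, and 0-1 laws. \emph{J. Symb. Log.}, 84, 2019.
\bibitem[Usv08]{Usv08} A.~Usvyatsov. Generic separable metric structures. \emph{Topology Appl.}, 155, 2008.
\end{thebibliography}

\end{document}
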